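# Isoparametric hypersurfaces in quaternionic and octonionic hyperbolic spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the isoparametric hypersurfaces of the quaternionic hyperbolic spaces and of the Cayley hyperbolic plane. This completes the classification in noncompact symmetric spaces of rank one. We assume neither completeness, constant principal curvatures, nor curvature-adaptedness. We also classify the isoparametric hypersurfaces in the product of any such space with a Euclidean space.

## 1. Introduction

A hypersurface is *isoparametric* if, locally, it and its nearby parallel hypersurfaces have constant mean curvature. Segre and Cartan classified these in Euclidean and real hyperbolic spaces in 1938 (see [C]). A central problem is to extend their work to other symmetric spaces.

For products, Tan–Xie–Yan [TXY] and de Lima–Pipoli [LP] treated $\mathbb RH^n\times\mathbb R^l$ and $S^n\times\mathbb R^l$; see also [CLY]. Li–Tan–Yao [LTY] treated products of two real hyperbolic spaces.

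For the remaining hyperbolic spaces, the best known results are as follows (see the survey [DDS2]).

- Díaz-Ramos, Domínguez-Vázquez and Sanmartín-López [DDS] solved the problem in $\mathbb CH^n$ by lifting to Lorentzian anti-de Sitter space. The analogous lift has index three for $\mathbb HH^n$ and does not exist for $\mathbb OH^2$.
- In $\mathbb HH^n$ and $\mathbb OH^2$ the homogeneous hypersurfaces are classified [BB, BT, DDR].
- Inhomogeneous examples are constructed in [DD], and isoparametric functions of a special rational form are classified in [CH].

To my knowledge, the general problem in $\mathbb HH^n$ and $\mathbb OH^2$ was open. We solve it.

Let $X=\mathbb FH^n$, where $\mathbb F\in\{\mathbb R,\mathbb C,\mathbb H,\mathbb O\}$ and $n\ge2$, with $n=2$ if $\mathbb F=\mathbb O$. Identify $X$ with its solvable Iwasawa group, whose Lie algebra is $\mathfrak a\oplus\mathbb F^{n-1}\oplus\operatorname{Im}\mathbb F$. For a proper real subspace $\mathfrak w\subset\mathbb F^{n-1}$, let $W_{\mathfrak w}$ be the connected subgroup with Lie algebra $\mathfrak a\oplus\mathfrak w\oplus\operatorname{Im}\mathbb F$.

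**Theorem A.** *A connected hypersurface of $\mathbb FH^n$ is isoparametric if and only if it is congruent to an open part of one of the following:*

1. *a horosphere;*
2. *a tube around a totally geodesic $\mathbb FH^k$, $0\le k<n$;*
3. *a tube around the totally geodesic $\mathbb RH^n\subset\mathbb CH^n$, $\mathbb CH^n\subset\mathbb HH^n$ or $\mathbb HH^2\subset\mathbb OH^2$;*
4. *a tube around some $W_{\mathfrak w}$. In codimension one, this means $W_{\mathfrak w}$ or one of its equidistant hypersurfaces.*

The cases $\mathbb F=\mathbb H,\mathbb O$ are new. The examples in 1–3 are homogeneous [BB], and those in 4 are isoparametric by [DD]. So we prove only the "only if" part.

In particular, every local isoparametric hypersurface extends to a complete one, and every focal submanifold is homogeneous. Combined with the description of the examples in [BB, DD], the theorem shows that all isoparametric hypersurfaces of $\mathbb OH^2$ have constant principal curvatures.

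The next result extends the classification in $\mathbb RH^n\times\mathbb R^l$ to every $\mathbb F$.

**Theorem B.** *The connected isoparametric hypersurfaces of $\mathbb FH^n\times\mathbb R^l$ are the open parts of:*

- *products of an isoparametric hypersurface of one factor with the other factor;*
- *level sets of the sum of a Busemann function on $\mathbb FH^n$ and a linear function on $\mathbb R^l$.*

**Method.** As in [TXY, LP], we start from the Jacobian $D(t)$ of the normal flow. Its complex zeros are Koike's complex focal radii. Koike [K] proved a Cartan identity for them in the curvature-adapted case. We prove one in general by stationary phase, in the spirit of Maslov's continuation through caustics (§3).

We then continue the normal geodesics to time $i\pi/2$, which gives a projectively dual submanifold (§4). Along suitable curves in its normal spaces, all derivatives of the distance function are polynomial. They are also bounded, hence constant, and this produces Killing fields (§5). These Killing fields force the classification (§§6–7).

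## 2. Preliminaries

Put $m=\dim\mathbb F-1$, $d=\dim X$ and $2\rho=d-1+m$. Let $G$ be the identity component of the isometry group, with Lie algebra $\mathfrak g$.

### 2.1. The projective model

We use the standard model (see [M2, §19]). Give the row space $\mathbb F^{n+1}$, with scalars on the left, the form $(x,y)=x\eta\bar y^T$. Here $\eta$ is real symmetric of signature $(n,1)$. Write
$$\langle x,y\rangle=\operatorname{Re}(x,y),\qquad \hat x=\eta\bar x^Tx,\qquad [x]=\hat x/(x,x).$$
The $[x]$ are the rank one idempotents of the Jordan algebra $\mathfrak J$ of self-adjoint matrices, on which $G$ acts linearly. They form two components,
$$X=\{[x]:(x,x)<0\},\qquad X^*=\{[x]:(x,x)>0\}.$$
A null vector $x$ defines a point of $\partial X$, also written $[x]$. On $X$ we have $\cosh^2\operatorname{dist}(p,p')=\operatorname{tr}(p\circ p')$.

A point $o=[\xi]\in X^*$, with $(\xi,\xi)=1$, represents the hyperplane $\{(x,\xi)=0\}\cong\mathbb FH^{n-1}$ of $X$. Its tangent space $T_o=\{x:(x,\xi)=0\}$ carries the metric $\langle\,,\rangle$, of index $m+1$. This is minus the holomorphic continuation of the metric of $X$.

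A unit speed geodesic of $X$ and its analytic continuation have the form
$$\gamma(t)=[z\cosh t+\xi\sinh t],\qquad \gamma(\tau+i\pi/2)=[\xi\cosh\tau+z\sinh\tau].\tag{1}$$
Thus $o=\gamma(i\pi/2)$ is the hyperplane through $\gamma(0)$ orthogonal to $\mathbb F\xi$. The velocity at $o$ is the unit timelike vector $z$.

*Octonions.* For $\mathbb F=\mathbb O$, the entries of a vector must generate an associative subalgebra. Using $G$, we always represent $o$ by a real vector $\xi$. A vector of $T_o$ then involves only two octonions, so the formulas make sense.

The group $G$ is transitive on the pairs $(o,z)$. Its stabilizer $\mathrm{Spin}(7)$ is transitive on $S^6\times S^7\subset z^\perp$. Hence $o$, $z$ and any one further tangent vector can be moved into the complex subplane. Constructions involving only these data are carried out there.

### 2.2. Jacobians

Consider a submanifold of $X$ (put $\epsilon=1$) or of $X^*$ (put $\epsilon=-1$). Its tangent space $U$ may be degenerate. Let $z\perp U$ satisfy $\langle z,z\rangle=\epsilon$, and let $\operatorname{pr}$ be the orthogonal projection onto $\mathbb Fz$. Define
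$$\beta_z(u,u')=\langle\nabla_uu',z\rangle,\qquad P_z(u,u)=\epsilon\langle\operatorname{pr}u,u\rangle=\operatorname{tr}(\hat u\circ\hat z)\ge0 .$$
We extend $\beta_z$ linearly and $P_z$ quadratically to all $z\perp U$.

Put $B=1+\operatorname{pr}$ on $z^\perp$, so that $\operatorname{tr}B=2\rho$. In a parallel frame, the Jacobi fields of the family of normal geodesics are
$$J(\tau)=\cosh(\tau B)u+B^{-1}\sinh(\tau B)v,$$
where $u\in U$, $v\in z^\perp$ and $\langle v,\cdot\rangle|_U=-\beta_z(u,\cdot)$. With $s=\tanh\tau$,
$$B\sinh(\tau B)^{-1}J(\tau)=(s^{-1}+s\operatorname{pr})u+v.\tag{2}$$
On the subspace $u=0$, the right side is the identity of $U^\perp\cap z^\perp$. On the quotient it induces a map $U\to U^*$. Hence the evaluation map $J\mapsto J(\tau)$ has determinant
$$\cosh^{2\rho}\!\tau\;\; s^{\,d-1-\dim U}\,\det\nolimits_U\big(\langle\,,\rangle-s\beta_z+\epsilon s^2P_z\big).\tag{3}$$
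Here we fix a basis of $U$. It induces a volume form on $U^\perp$, and we give $U^\perp\cap z^\perp$ the contraction of this form with $z$.

## 3. A Cartan identity

Let $\Sigma\subset X$ be isoparametric. It has constant mean curvature, so it is real analytic. It therefore suffices to identify an open part of $\Sigma$.

Let $\gamma_y$, $y\in\Sigma$, be the normal geodesics. Let $f$ be the signed distance from $\Sigma$, and put $S=\nabla^2f|_{T\Sigma}$. Then
$$D(t)=\det\big(\cosh tB+B^{-1}\sinh(tB)\,S\big)$$
is independent of $y$, and $\Delta f=h(f)$ with $h=D'/D$. The function $e^{2\rho t}D(t)$ is a polynomial in $e^{2t}$ of degree at most $2\rho$.

**Proposition 1.** *All residues of $h^2$ vanish, and $h(\pm\infty)^2=4\rho^2$. Consequently, either $D=e^{\pm2\rho t}$ and $\Sigma$ lies in a horosphere, or, after a real translation of $t$,*
$$D(t)=\mathrm{const}\cdot\prod_k\sinh^{m_k}(t-i\theta_k),\qquad \theta_k\in\mathbb R,\quad\sum_k m_k=2\rho.\tag{4}$$

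*Proof.* Let $\Theta(r)=\sinh^{d-1}r\,\cosh^mr$. The function $(\Theta^{1/2})''/\Theta^{1/2}-\rho^2$ is a linear combination of $\sinh^{-2}r$ and $\cosh^{-2}r$. It therefore equals $2b'(r)$ for some $b$ rational in $e^{2r}$. With $r=\operatorname{dist}(x,y)$, put
$$k_\lambda(x,y)=e^{i\lambda r}\,\Theta(r)^{-1/2}\Big(1+\frac{b(r)}{i\lambda}\Big).$$
Then
$$(\Delta_x+\lambda^2+\rho^2)k_\lambda=(i\lambda)^{-1}e^{i\lambda r}\Theta^{-1/2}b''.$$

Integrate $k_\lambda$ over $\Sigma$ against a cutoff of small support that equals $1$ near $y_0$. Take $x=\gamma_y(t)$ with $y$ near $y_0$ and $t>0$ small. The phase has the single critical point $y$. Its Hessian there is $B\coth tB+S$, of determinant $D/\Theta$. By stationary phase [H, §7.7], the integral is a constant times
$$\lambda^{-(d-1)/2}e^{i\lambda t}D(t)^{-1/2}\Big(1+\frac{a_1(y,t)}{i\lambda}+O(\lambda^{-2})\Big),$$
and the expansion may be differentiated in $x$.

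Apply $\Delta+\lambda^2+\rho^2$. The result is $O(\lambda^{-(d+1)/2})$, so the term of order $\lambda^{-(d-1)/2}$ vanishes:
$$2\,\partial_ta_1=\tfrac12h'+\tfrac14h^2-\rho^2.\tag{5}$$

The stationary phase formula expresses $a_1$ as a polynomial in $b$, the inverse Hessian, and the $y$-derivatives of positive order of $r$ and $\log\Theta(r)$. All of these are rational in $e^{2t}$. Indeed, by §2.1, $\cosh 2\operatorname{dist}(\gamma_y(t),y')$ is a Laurent polynomial in $e^{2t}$ with coefficients smooth in $y'$.

By (5), $h^2-4\rho^2$ is therefore the $t$-derivative of a rational function of $e^{2t}$. Such a derivative has no residues, and its expansions at $t=\pm\infty$ have no constant term. This proves the first assertion.

Suppose $D$ has no complex zeros. Then $D=e^{\pm2\rho t}$. The operator $B\coth tB+S$ is nonsingular for all real $t\neq0$, and letting $t\to\pm\infty$ gives $-B\le S\le B$. Since $\operatorname{tr}S=\pm\operatorname{tr}B$, we get $S=\pm B$. All the Jacobi fields then decay in one direction. So the normal geodesics have a common endpoint, and $\Sigma$ lies in a horosphere.

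Otherwise $h(\pm\infty)=\pm2\rho$. Hence $D$ is proportional to $\prod\sinh^{m_k}(t-t_k)$, with $\sum m_k=2\rho$ and the $t_k$ distinct modulo $i\pi$. The residue condition reads
$$\sum_{k'\ne k}m_{k'}\coth(t_k-t_{k'})=0.\tag{6}$$
The real part of $\coth w$ has the sign of $\operatorname{Re}w$. Choosing $k$ with $\operatorname{Re}t_k$ maximal shows that all the $t_k$ have the same real part. ∎

Until §8 we assume (4), and we shift $f$ and the parameters of the $\gamma_y$ accordingly.

At a real focal point, the nullity equals the order of the zero of $D$. So $y\mapsto\gamma_y(0)$ has constant rank. Its local image is a connected submanifold $L$, possibly a hypersurface. This identifies $\Sigma$ locally with an open subset of the unit normal bundle $\nu^1L$.

Write $W=T_pL$, and let $A_\xi$ be the shape operator of $L$. By (3), (4) and analyticity,
$$\det\nolimits_W(1-sA_\xi+s^2P_\xi)\ \text{ is independent of }\xi\in\nu^1L\text{ and has no real root.}\tag{7}$$
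This real polynomial has only imaginary roots, so it is even. Thus (7) holds on both components of $\nu^1L$ when $L$ is a hypersurface. From now on we take $\Sigma=\nu^1L$.

## 4. The dual submanifold

Define $\Phi:\Sigma\to X^*$ by $\Phi(y)=\gamma_y(i\pi/2)$. Let $\Omega$ be a small connected open set on which $\Phi$ has constant rank, and let $\Gamma=\Phi(\Omega)$. At $o\in\Gamma$ put
$$U=T_o\Gamma,\qquad N=U^\perp,\qquad U_0=U\cap N.$$
The velocity $z=\dot\gamma_y(i\pi/2)$ lies in $N$. By dimension, $y\mapsto(o,z)$ identifies $\Omega$ with an open subset of the bundle $N^1\Gamma$ of unit timelike normal vectors.

For $z\in N$, define the form $\mathcal G_z=\langle\,,\rangle-\beta_z-P_z$ on $U$. Put $j(z)=\det\mathcal G_z$, a polynomial on $N$. Comparing (3) with (4) gives
$$\det\mathcal G_{sz}=j(z)\varphi(s),\qquad j(z)\ne0\qquad(z\in\Omega).\tag{8}$$
Here $\varphi$ is a fixed polynomial with no nonzero real root.

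Formula (3) has two further consequences.

- We have $U_0=0$ if and only if $\dim\ker d\Phi$ equals the order of vanishing of $D$ at $i\pi/2$.
- The volume densities of the parallel hypersurfaces are constant multiples of $|j|\,do\,d\sigma$. Here $do$ is a density on $\Gamma$, and $d\sigma$ is the density on the unit quadric of $N$ induced by Lebesgue measure.

We identify a Jacobi field that vanishes at $o$ with its derivative there, a vector in $N\cap z^\perp$.

**Lemma 2.** *Let $z\in\Omega$.*

(a) *$\operatorname{index}U+\dim U_0=\operatorname{rank}P_z|_U$.*

(b) *$\beta_z$ vanishes on $U_0\times U_0$. For $\zeta\in U_0$, choose $u\in U$ with $\langle u,\cdot\rangle=\beta_z(\zeta,\cdot)$ on $U$. Then*
$$Q_z(\zeta):=P_z(\zeta,\zeta)+\langle u,u\rangle\ge0.$$

(c) *If $U_0\ne0$, the inverse of the evaluation map $J\mapsto J(t)$ has a pole of order at least two at $i\pi/2$. The image $I_z$ of its leading coefficient lies in $U_0$. If $Q_z$ is definite, then $I_z=U_0$. Otherwise $I_z\subset\ker Q_z$.*

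*Proof.* Let $r=\operatorname{rank}P_z|_U$. The form $\mathcal G_{sz}$ has index at least $r$ for large $|s|$. By (8), this holds for all real $s\ne0$.

On the other hand, $\ker P_z|_U=U\cap(\mathbb Fz)^\perp$ is positive definite and has codimension $r$ in $U$. Hence $\operatorname{index}U+\dim U_0\le r$.

For small $s$, the index of $\mathcal G_{sz}$ is $\operatorname{index}U$ plus the index of its Schur complement on $U_0$. So (a) holds, and this Schur complement is negative definite for small $s$ of either sign. Its linear term $-s\beta_z|_{U_0}$ must therefore vanish. It then equals $-s^2Q_z+O(s^3)$, which proves (b).

If $U_0\ne0$, then $\mathcal G_{sz}^{-1}$ has a pole at $s=0$. Its leading coefficient is symmetric with image in $U_0$. It is therefore also the leading coefficient of the inverse of the Schur complement. So its image is $U_0$ if $Q_z$ is definite, and lies in $\ker Q_z$ otherwise.

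Finally, the right side of (2) equals a given $w\in z^\perp$ exactly when
$$u=s\,\mathcal G_{sz}^{-1}\big(\langle w,\cdot\rangle|_U\big),\qquad v=w-(s^{-1}+s\operatorname{pr})u.$$
Thus the inverse of evaluation has a pole of order one more than that of $\mathcal G_{sz}^{-1}$, with the same leading image. ∎

## 5. Constant Jacobians produce symmetries

**Lemma 3.** *Fix $t_1>0$. There are constants $C_k$, $k\ge1$, such that every local solution of $|\nabla f|=1$, $\Delta f=h(f)$ on $X$ satisfies $|\nabla^kf|\le C_k$ wherever $f=t_1$.*

*Proof.* Let $u=\phi(f)$, where $\phi'=1/D$. Then $u$ is harmonic, and $\Delta^k(u^2)$ is a function of $f$ determined by $\phi$ and $h$.

The curvature tensor is parallel. Commuting derivatives therefore shows that $\Delta\nabla^iu$ is a parallel endomorphism applied to $\nabla^iu$. Induction gives
$$\Delta^k(u^2)=2^k|\nabla^ku|^2+\sum_{i<k}q_{k,i}(\nabla^iu),$$
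where the $q_{k,i}$ are parallel quadratic forms depending only on $X$. A second induction bounds each $|\nabla^ku|$, and hence each $|\nabla^kf|$. ∎

**Proposition 4.** *Let $(o,z)\in\Omega$, and let $g_s$ be a one-parameter subgroup of $G$ fixing $o$. Suppose that:*

- *the matrix entries of $g_s$ on $\mathfrak J$ lie in $\mathcal R=\mathbb R[s]$ or in $\mathcal R=\mathbb R[e^s,e^{-s}]$;*
- *$g_sz\in N$ and $j(g_sz)=j(z)$ for all $s\in\mathbb R$.*

*Then the generator of $g_s$ is everywhere tangent to the parallel hypersurfaces, to $L$ and to $\Gamma$.*

*Proof.* For a normal vector $v$ of $\Gamma$ at $[\xi]$ with $\langle v,v\rangle<-1$, put $\Psi(v)=[\xi+v]\in X$. By (1), this is the point of the corresponding geodesic with $\coth^2t=-\langle v,v\rangle$ and $t>0$.

The identity in (8) continues analytically to a neighbourhood of the whole curve $g_sz$ in $N^1\Gamma$. So $\Psi$ is a local diffeomorphism near each $2g_sz$. There the function $f_s=t\circ\Psi^{-1}$ solves the equations of Lemma 3. All the germs $f_s\circ g_s$ are based at $x_0=\Psi(2z)$, and they have the same value at $x_0$.

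Trivialize the normal bundle of $\Gamma$ analytically and linearly on the fibres, and fix an analytic chart at $x_0$. As a $\mathfrak J$-valued function, $\Psi$ is a fibrewise quadratic polynomial divided by $1+\langle v,v\rangle$. This denominator equals $-3$ at $2g_sz$. Hence all Taylor coefficients of $g_s^{-1}\Psi$ at $2g_sz$ lie in $\mathcal R$. The same holds for the function $t$.

By (3) and the constancy of $j(g_sz)$, the Jacobian determinant of $g_s^{-1}\Psi$ at $2g_sz$ is a nonzero constant. So the inverse power series also has coefficients in $\mathcal R$.

Thus every Taylor coefficient of $f_s\circ g_s$ at $x_0$ lies in $\mathcal R$. By Lemma 3 it is bounded for $s\in\mathbb R$, and so it is constant. For small $s$ this says $f_0\circ g_s=f_0$. The generator therefore annihilates $f$ on an open set, and hence everywhere by analyticity. Its local flow permutes the normal geodesics, so it preserves $L$ and $\Gamma$. ∎

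The dimension of $\ker d\Phi$ never exceeds the order of vanishing of $D$ at $i\pi/2$. This leaves two cases.

- *Nondegenerate case:* equality holds on all of $\Sigma$. Then $\Phi$ has constant rank and $U_0=0$ everywhere.
- *Degenerate case:* the inequality is strict on the open set where $\Phi$ has maximal rank. There $U_0\ne0$.

## 6. The nondegenerate case

We show that $L$ is totally geodesic. For a unit normal $\xi$ at $p\in L$, put
$$K_\xi=W\cap(\mathbb F\xi)^\perp=\ker P_\xi|_W.$$
By (7), $1-sA_\xi+s^2P_\xi$ is positive definite for all real $s$. Hence
$$\langle A_\xi K_\xi,K_\xi\rangle=0.\tag{9}$$

A Jacobi field with initial data $(u,v)$ at $p$ vanishes at $i\pi/2$ exactly when $u\perp\mathbb F\xi$ and $v\in\mathbb F\xi$. The projection of $\mathbb F\xi$ to $W$ is $W\ominus K_\xi$. So by (9), every $u\in K_\xi$ occurs for such a field in our family.

Identify $(\mathbb Fz)^\perp$ with $(\mathbb F\xi)^\perp$ by (1). We have just shown that the projection of $N$ to this space has image $K_\xi$.

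By Lemma 2(a), the kernel $N\cap\mathbb Fz$ of this projection has dimension $m+1-\operatorname{index}U=\operatorname{index}N$. Its orthogonal complement $N_+$ in $N$ is therefore positive definite, and it projects isomorphically onto $K_\xi$. Since $N$ is everywhere nondegenerate, $\dim K_\xi$ is independent of $\xi$.

**Lemma 5.** *For $0\ne u\in K_\xi$, let $\sigma_u$ be the isometry fixing $p$ whose differential is $+1$ on $\mathbb Fu$ and $-1$ on $(\mathbb Fu)^\perp$. Then $\sigma_u$ preserves the germ of $L$ at $p$. If $n=2$, then moreover $N$ has split signature.*

*Proof.* Choose a unit vector $x\in N_+$ projecting to a multiple of $u$. Let $g_s$ multiply the null lines $\mathbb F(z\pm x)$ by $e^{\pm s}$ and fix the orthogonal complement of their sum. Then $g_s$ fixes $o$, and $g_sz=z\cosh s+x\sinh s\in N$.

Setting $s=0$ in (8) shows that $j$ is constant along this curve. By Proposition 4, $g_s$ preserves the germ of $\Gamma$ at $o$.

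In normal coordinates at $o$, the group $g_s$ is linear with weights in $\{-1,0,1\}$. The germ of $\Gamma$ is the graph of an equivariant analytic map $U\to N$. Every Taylor term of this map has weight zero, so the germ is also invariant under the real isometry $g_{i\pi}$.

This isometry is $-1$ on $\mathbb Fz+\mathbb Fx=\mathbb Fz+\mathbb Fu$ and $+1$ on the orthogonal complement. So it equals $\sigma_u$. The germ of $L$ is the image under $v\mapsto[v]$ of the germ of $N^1\Gamma$ at either $z$ or $-z$. Hence $\sigma_u$ preserves it.

If $n=2$, the weight $0$ does not occur in $T_o$. The nondegenerate space $N$ is then the sum of two isotropic eigenspaces, so it has split signature. ∎

Suppose first that $K_\xi=W$ for every $\xi$. Then $W$ is a union of $\mathbb F$-lines, and $A_\xi=0$ by (9). So $L$ is open in some $\mathbb FH^k$, which is case 2 of Theorem A.

Now suppose $K_\xi\ne W$. We claim that $K_\xi\ne0$, and that for $n\ge3$ it does not lie in an $\mathbb F$-line.

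Assume otherwise. Let $\ell=0$ if $K_\xi=0$, and let $\ell$ be the $\mathbb F$-line containing $K_\xi$ if not. By Lemma 5, $W=K_\xi\oplus W'$ with $W'\subset\ell^\perp$ and $0<\dim W'\le m$. For $0\ne w\in W'$ we have
$$\dim(W'+\mathbb Fw)\le2m<\dim\ell^\perp.$$
So some unit vector $\xi'\in\ell^\perp$ is orthogonal to $W'+\mathbb Fw$. It is normal to $L$, and $K_{\xi'}\supset K_\xi\oplus\mathbb Rw$. This contradicts the constancy of $\dim K_\xi$ and proves the claim.

*The case $n\ge3$.* By the claim and Lemma 5, $K_\xi$ contains nonzero vectors $u,u'$ with $\mathbb Fu\perp\mathbb Fu'$. Both reflections $\sigma_u,\sigma_{u'}$ reverse $\xi$, so both anticommute with $A_\xi$. The only possible nonzero block of $A_\xi$ therefore pairs $W\cap\mathbb Fu$ with $W\cap\mathbb Fu'$. This block vanishes by (9).

*The case $n=2$.* Here $K_\xi=W\cap\mathbb Fu$, where $\mathbb Fu=(\mathbb F\xi)^\perp$. If $\mathbb Fu\subset W$, split signature forces $N=T_o$. Then $\Gamma$ is a point and $K_\xi=W$, contrary to assumption.

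So $\mathbb Fu\not\subset W$. Since $W$ is $\sigma_u$-invariant, $\mathbb Fu$ contains a unit normal $\xi'$. Take $0\ne u'\in K_{\xi'}$. Then $\sigma_u\sigma_{u'}$ is the geodesic symmetry at $p$, and it preserves $L$. So the second fundamental form vanishes at $p$.

In both cases $L$ is totally geodesic. It lies in no hyperplane, because $K_\xi\neq W$ for all $\xi$. By Wolf's classification [W] and duality, a complete totally geodesic submanifold either lies in an $\mathbb F$-line or is a standard $\mathbb KH^k$ for a division subalgebra $\mathbb K\subset\mathbb F$. Hence $L$ is open in $\mathbb KH^n$ with $\kappa=\dim\mathbb K\le m$.

Choose $\xi$ in an $\mathbb F$-line that meets $W$. Then $P_\xi|_W$ is a projection of rank $\kappa$, and (3) gives
$$D(t)=\mathrm{const}\cdot\sinh^{d-1-n\kappa}t\;\cosh^{m+(n-2)\kappa}t\;\cosh^\kappa2t.$$
By (6) at $t=i\pi/4$, the first two exponents are equal. This says $m+1=2\kappa$, which is case 3 of Theorem A.

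## 7. The degenerate case

Choose $\Omega$ with $U_0\ne0$. Let $q\ge2$ be the largest pole order in Lemma 2(c) that occurs on $\Omega$. Shrink $\Omega$ so that this order occurs at every point.

### 7.1. Null lines with constant Jacobian

**Lemma 6.** *If $z\in\Omega$ and $\zeta\in I_z$, then $j(z+s\zeta)$ is independent of $s$.*

*Proof.* A dot between vectors denotes the holomorphic extension of the metric of $X$. Put $\tau=t-i\pi/2$.

*A generating function.* Let $\psi(x,y)=1+\operatorname{dist}(x,\gamma_y(1))$, and let $\nabla$ act on $x$. Then $\nabla\psi\cdot\nabla\psi=1$. At $x=\gamma_y(t)$ with $t>1$ we have $\partial_y\psi=0$ and $\nabla\psi=\dot\gamma_y$. By §2.1, $\psi$ continues analytically along $\gamma_y$ to $t=i\pi/2$, along any path avoiding the zeros of $\sinh2(t-1)$.

In local coordinates $y$, define the following quantities at $(\gamma_y(t),y)$:
$$M=\partial_y^2\psi,\qquad C=\partial_y^3\psi,\qquad E=\nabla\partial_y\psi,\qquad F=\nabla\partial_y^2\psi.$$
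Write $J_v=\partial_v\gamma_y(t)$. The map $E$ is given by $Ev=-B\sinh((t-1)B)^{-1}J_v(1)$. It is an isomorphism onto $\dot\gamma^\perp$ near $\tau=0$.

Differentiating $\partial_y\psi(\gamma_y(t),y)=0$ and $\nabla\psi\cdot\nabla\psi=1$ gives
$$M(v,w)=-J_v\cdot Ew,\qquad\dot M(v,w)=-Ev\cdot Ew,\tag{10}$$
$$\dot C(w_1,w_2,w_3)=-\sum_{\rm cyc}F(w_1,w_2)\cdot Ew_3.\tag{11}$$
The chain rule gives
$$(\partial_vM)(w_1,w_2)=C(v,w_1,w_2)+F(w_1,w_2)\cdot J_v.\tag{12}$$
By (10), $\tau^qM^{-1}$ is analytic at $\tau=0$. Its value there is a symmetric contravariant tensor $T$ on $\Omega$. Its image is tangent to the fibres of $\Phi$ and equals $I_z\subset U_0$.

*$T$ is constant along its own image.* Fix $y_0\in\Omega$ and $o=\Phi(y_0)$. The map $y\mapsto\nabla\psi(o,y)$ is a local diffeomorphism onto the unit timelike quadric of $T_o$. On the fibre $\Phi^{-1}(o)$ it is $y\mapsto z$. Use it to pull back geodesic normal coordinates of the quadric. In these coordinates, the component of $F$ orthogonal to $\dot\gamma$ is $O(\tau)$ at $y_0$.

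Take constant covectors $\alpha_1,\alpha_2,\alpha_3$, and put $w_i(\tau)=\tau^qM^{-1}\alpha_i$ at $y_0$. Applying (10) to the equation $Mw_i=\tau^q\alpha_i$ and to its derivative gives
$$J_{w_i}=O(\tau^q),\qquad Ew_i+J_{\dot w_i}=O(\tau^{q-1}).\tag{13}$$
Both vectors are orthogonal to $\dot\gamma$. Equation (12) becomes
$$C(v,w_1,w_2)=-\tau^q\,\partial_v(\tau^qM^{-1})(\alpha_1,\alpha_2)-F(w_1,w_2)\cdot J_v.\tag{14}$$
Taking $v=w_3$ in (14) yields
$$C(w_1,w_2,w_3)=-\tau^q\,(\partial_{w_3(0)}T)(\alpha_1,\alpha_2)+O(\tau^{q+1}).$$
On the other hand, take $v=\dot w_3$ in (14), permute cyclically, and use (11) and (13). This gives
$$\frac d{d\tau}\big[C(w_1,w_2,w_3)\big]=-\sum_{\rm cyc}F(w_1,w_2)\cdot(Ew_3+J_{\dot w_3})+O(\tau^q)=O(\tau^q).$$
Comparing the last two formulas, we get $\partial_{w_3(0)}T=0$.

The second fundamental form of the quadric vanishes on the isotropic space $U_0$. So if we regard $T$ on the fibre as a function $z\mapsto T_z\in S^2U_0$, we have proved
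$$\partial_\zeta T_z=0\qquad\text{for all }\zeta\in I_z.\tag{15}$$

*A volume-preserving flow.* For a Killing field $Y$, the function $\mu=Yf=Y\cdot\dot\gamma$ is constant along the normal geodesics. It satisfies $\Delta\mu=h'(f)\mu$. If $g_t$ is the metric of the parallel hypersurface at time $t$, this reads
$$\operatorname{div}(g_t^{-1}d\mu)=h'(t)\mu,$$
with the divergence taken with respect to $|j|\,do\,d\sigma$. Both sides are meromorphic in $t$.

By (10), $g_t^{-1}=\partial_t(M^{-1})$, whose leading term is $-q\tau^{-q-1}T$. The function $h'$ has at most a double pole, and $q+1\ge3$. Hence the vector field $V=T\,d\mu$ is divergence free.

On a fibre, $V(z)$ is the contraction of $T_z$ with the constant vector $Y_o$. Choose $Y$ so that $V(z)=\zeta$ at the given point. By (15), $\partial_VV=0$, so the local flow of $V$ is $z\mapsto z+sV(z)$.

This flow preserves the cosets of $U_0$, and $d\sigma$ is invariant under translation by $U_0$. Preservation of volume therefore reads
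$$j(z+s\zeta)\,\det\big(1+s\,dV_z|_{U_0}\big)=j(z).$$
Both factors on the left are polynomials in $s$, and $j(z)\ne0$. So both are constant. ∎

For $0\ne\zeta\in I_z$, the number $(z,\zeta)$ is nonzero and imaginary. Hence
$$Y^{z,\zeta}:x\mapsto(x,\zeta)(z,\zeta)^{-1}\zeta$$
is a nilpotent element of $\mathfrak g$. Its flow fixes $o$ and sends $z$ to $z+s\zeta$. Its only fixed point in $X\cup\partial X$ is $[\zeta]$. By Lemma 6 and Proposition 4, $Y^{z,\zeta}$ is everywhere tangent to $\Gamma$.

### 7.2. The point at infinity is constant

**Lemma 7.** *The points $[\zeta]\in\partial X$, for $z\in\Omega$ and $0\ne\zeta\in I_z$, all coincide.*

*Proof.* Suppose not. Let $\mathfrak h$ be the Lie algebra generated by all the $Y^{z,\zeta}$. Its elements are tangent to $\Gamma$.

**Step 1: $\mathfrak h$ is semisimple.** The corresponding group is generated by unipotent one-parameter subgroups. So $\mathfrak h$ is algebraic and its radical is unipotent. A nonzero radical would have a unique fixed point in $\partial X$. That point would be fixed by $\mathfrak h$, and so it would equal every $[\zeta]$. Hence $\mathfrak h$ is semisimple.

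By the Karpelevich–Mostow theorem [M1], $\mathfrak h$ is stable under the Cartan involution $\theta$ at some point of $X$. The orbit $\mathcal Y$ of that point is totally geodesic. Every $[\zeta]$ lies in $\partial\mathcal Y$, since the corresponding unipotent isometries have a fixed point in the closed ball $\overline{\mathcal Y}$.

**Step 2: coordinates.** Fix $(o,z)\in\Omega$ and $0\ne\zeta\in I_z$. Choose coordinates $x=(x^+,x^0,x^-)\in\mathbb F\oplus\mathbb F^{n-1}\oplus\mathbb F$ with
$$(x,y)=x^+\overline{y^-}+x^-\overline{y^+}+(x^0,y^0),\qquad \zeta=(\nu,0,0),$$
in which $\theta$ is minus the conjugate transpose. Put $e=[\zeta]$.

Since $e\in\partial\mathcal Y$, the algebra $\mathfrak h$ contains $H:x\mapsto(x^+,0,-x^-)$. The root vectors of $H$ are, for $v\in\mathbb F^{n-1}$ and $b\in\operatorname{Im}\mathbb F$,
$$X_vx=(-(x^0,v),\,x^-v,\,0),\qquad Y_bx=(x^-b,0,0),$$
$$\bar X_vx=(0,\,x^+v,\,-(x^0,v)),\qquad\bar Y_bx=(0,0,x^+b).$$
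The involution $\theta$ exchanges the barred and unbarred elements. So there are real subspaces $\mathfrak v_0$ and $\mathfrak z_0$ such that $X_v,\bar X_v\in\mathfrak h$ exactly when $v\in\mathfrak v_0$, and $Y_b,\bar Y_b\in\mathfrak h$ exactly when $b\in\mathfrak z_0$.

Since $[\bar Y_b,X_v]=\pm\bar X_{bv}$, we have $\mathfrak z_0\mathfrak v_0\subset\mathfrak v_0$. Also $Y^{z,\zeta}=Y_a$, where
$$z^-a=\nu,\qquad 0\ne a\in\mathfrak z_0.\tag{16}$$

Write $o=[\xi]$ with $\xi=(c,\xi^0,0)$ and $|\xi^0|=1$, taking $\xi^0=1$ if $n=2$. Put
$$\mathcal K=\{(\xi^0,v):v\in\mathfrak v_0\}\subset\mathbb F.$$
Then $\mathcal K\mathfrak z_0\subset\mathcal K$.

Changing coordinates by $\exp X_v$, with $v\in\mathfrak v_0$, adds an arbitrary element of $\mathcal K$ to $c$. So we may assume $c\perp\mathcal K$. Using the centralizer of $H$, we may also assume that $\xi$ is real and $c\in\{0,1\}$. For $\mathbb O$ this uses the transitivity of $\mathrm{Spin}(7)$ on $S^7$.

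Each matrix $Z$ above defines a Killing field on $X^*$ with
$$Z_o=Z\xi-(Z\xi,\xi)\xi,\qquad\nabla_\zeta Z\equiv Z\zeta-(Z\xi,\xi)\zeta\pmod{\mathbb F\xi}.\tag{17}$$
For $\mathbb F=\mathbb O$, these traceless matrices act on $\mathfrak J$ by commutators. Formula (17), the bracket relation, and the action of $Y_b$ on each coordinate of $T_o$ involve only two octonions at a time. They therefore follow from the quaternionic case. The same holds for the action of $\bar Y_b$ on $T_o$ when $c=0$.

We will show that $\langle z^+,z^-\rangle=0$. This is a contradiction, since it gives $\langle z,z\rangle=|z^0|^2\ge0$.

If $c=0$, then $\bar Y_a$ fixes $o$ and so preserves $N$. Hence
$$0=\langle\bar Y_az,\zeta\rangle=\langle z^+a,z^-a\rangle=|a|^2\langle z^+,z^-\rangle,$$
as required.

Now let $c=1$. Since $1\perp\mathcal K$ and $\mathcal K\mathfrak z_0\subset\mathcal K$, we have $\mathfrak z_0\perp\mathcal K$. The relations $z\perp(\bar Y_b)_o$ give
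$$z^+\perp\mathfrak z_0.\tag{18}$$
So it suffices to prove that $z^-\in\mathfrak z_0$.

**Step 3: the tangent space of $\Gamma$.** Given $u\in U$, choose a curve $(o_s,z_s)$ in $\Omega$ through $(o,z)$ with $\dot o_0=u$. Extend $\zeta$ smoothly to $\zeta_s\in I_{z_s}$, using the tensor $T$.

The points $[\zeta_s]$ lie in $\partial\mathcal Y$. Hence $[\zeta_s]=\exp(Z_s)e$ for a smooth curve $Z_s$ in the span of the barred elements of $\mathfrak h$, with $Z_0=0$. Write $\dot Z_0=\bar X_v+\bar Y_b$.

The curve $\exp(-Z_s)o_s$ lies in the set of hyperplanes through $e$. This set is totally geodesic in $X^*$, being the common zero set of all the fields $Y_{b'}$, $b'\in\operatorname{Im}\mathbb F$. Its tangent space at $o$ is $\{x^-=0\}$. The vectors $\exp(-Z_s)\zeta_s$ are tangent to it. Differentiating and using (17), we obtain
$$u^-\in b+\mathcal K,\qquad(\nabla_u\zeta_s)^-=\nu b,\qquad b\in\mathfrak z_0.\tag{19}$$
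Since $U$ contains $Z_o$ for all $Z\in\mathfrak h$, it follows that $\{u^-:u\in U\}=\mathfrak z_0\oplus\mathcal K$. Consequently
$$x=(x^+,0,0)\in N\qquad\text{whenever }x^+\perp\mathfrak z_0\oplus\mathcal K.\tag{20}$$
In particular, $H_o=(1,0,0)$ lies in $U_0$.

**Step 4: conclusion.** Suppose $Q_z$ is definite. Then $(1,0,0)\in I_z$ by Lemma 2(c). Applying (16) to this vector gives $z^-a'=1$ for some $a'\in\mathfrak z_0$. So $z^-\in\mathfrak z_0$.

Otherwise $Q_z(\zeta)=0$. Take $u$ as in Lemma 2(b), and let $b$ be given by (19). For $Z\in\mathfrak h$ we have
$$\langle u,Z_o\rangle=\beta_z(\zeta,Z_o)=\langle\nabla_\zeta Z,z\rangle.\tag{21}$$
Taking $Z=X_v$ gives $u^-\perp\mathcal K$, so $u^-=b$.

For $x$ as in (20), the function $s\mapsto Q_{z+sx}(\zeta)$ is nonnegative near $s=0$ and vanishes at $s=0$. Its summand $P_{z+sx}(\zeta,\zeta)=|\nu|^2|z^-|^2$ is constant. Differentiating and using (19) gives
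$$0=\beta_x(\zeta,u)=\langle\nu b,x^+\rangle.$$
Thus $\nu b\in\mathfrak z_0\oplus\mathcal K$. Since $\zeta\in N$, we have $\nu\perp\mathcal K$, and hence $\nu b\perp\mathcal K$. Therefore $b':=\nu b$ lies in $\mathfrak z_0$.

Let $w=(\bar Y_b)_o=(-b,-b\xi^0,b)$. Then $\langle w,w\rangle=-|b|^2$. By (17), (18) and (21),
$$\langle u,w\rangle=\langle\nu b,z^+\rangle-\langle b\nu,z^-\rangle=-\langle b,z^-\bar\nu\rangle.$$
Moreover $(u-w)^-=0$, so $\langle u-w,u-w\rangle\ge0$. It follows that
$$0=Q_z(\zeta)\ge|\nu|^2|z^-|^2+2\langle u,w\rangle-\langle w,w\rangle=|z^-\bar\nu-b|^2.$$
Hence $b=z^-\bar\nu$, which is nonzero. Then $|\nu|^2z^-=b\nu=bb'b^{-1}$. This lies in the real span of $b$ and $b'$, so again $z^-\in\mathfrak z_0$. ∎

### 7.3. End of the proof of Theorem A

Let $e$ be the point given by Lemma 7. For every $\xi$ in an open subset of $\nu^1L$, the hyperplane orthogonal to $\mathbb F\xi$ passes through $e$. An open subset of a normal sphere spans the normal space. So for $p$ in an open subset of $L$, the $\mathbb F$-line through $p$ and $e$ is tangent to $L$.

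These lines are the fibres of the projection
$$\varpi:X\to\mathbb F^{n-1},\qquad[x^+,x^0,1]\mapsto x^0.$$
Hence locally $L=\varpi^{-1}(L')$ for a submanifold $L'$ of Euclidean space.

The preimages under $\varpi$ of proper real affine subspaces are the translates of the $W_{\mathfrak w}$. Let $\widetilde L$ be the preimage of the affine tangent space of $L'$ at $\varpi(p)$. The submersion $\varpi$ is horizontally conformal, and its dilation $\lambda$ is the exponential of a Busemann function at $e$. Comparing the tangent submanifolds $L$ and $\widetilde L$ gives
$$A_\xi=\widetilde A_\xi+\lambda A'_\xi,$$
where $A'_\xi$ is the Euclidean shape operator of $L'$, extended by zero on the fibre.

Move $p$ along the geodesic towards $e$. The transvections along this geodesic preserve $\widetilde L$. So $\widetilde A_\xi$ and $P_\xi$ stay constant while $\lambda$ varies. By (7), $\operatorname{tr}A_\xi^2-2\operatorname{tr}P_\xi$ is constant. Its coefficient of $\lambda^2$ is $\operatorname{tr}(A'_\xi)^2$, so $A'_\xi=0$.

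Thus $L'$ is affine, and $L$ is congruent to an open part of some $W_{\mathfrak w}$. This is case 4, and Theorem A is proved. ∎

## 8. Proof of Theorem B

The listed hypersurfaces are clearly isoparametric. Conversely, let $\Sigma\subset X\times\mathbb R^l$ be isoparametric, with $f$, $S$ and $D$ defined as in §3 by the normal flow.

Write the unit normal as $(c\,n_1,c'n_2)$, with $n_1,n_2$ unit vectors, $c,c'\ge0$ and $c^2+c'^2=1$. If $cc'\equiv0$, then $\Sigma$ is open in a product. So by analyticity we may work where $0<c<1$.

We use a two-parameter determinant, as in [LTY]. Split $T_y\Sigma$ into $n_1^\perp\subset TX$ and its orthogonal complement, on which the Jacobi operator vanishes. Put
$$\mathcal D_y(v,w)=\det\Big[(\cosh vB\oplus1)+\big((cB)^{-1}\sinh vB\oplus w\big)S\Big]=\sum_{k\in\mathbb Z}p_{k,y}(w)e^{kv}.$$
The sum is finite, the $p_{k,y}$ are polynomials, and $D(t)=\mathcal D_y(ct,t)$. Moreover, $\mathcal D_y(v,0)$ is the Jacobian of the normal flow of the slice $\Sigma\cap(X\times\{\mathrm{pt}\})$ inside $X$.

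Suppose $c$ is not locally constant. The exponents of $D$ then lie in $c\mathbb Z$ for an interval of values of $c$, so $D$ is a polynomial. Hence $p_{k,y}=0$ for $k\ne0$, and $\mathcal D_y(v,0)\equiv1$. The slices are then isoparametric in $X$ with $h\equiv0$, contrary to Proposition 1. So $c$ is constant.

Differentiating the constant $c^2$ shows that $\nabla^2f$ annihilates $n_1$ and $n_2$. These are therefore commuting geodesic fields. The map $\exp(vn_1+wc'n_2)$ has Jacobian $\mathcal D_y(v,w)$ and raises $f$ by $t=cv+c'^2w$. The chain rule and analytic continuation give
$$\mathcal D_y(v,w)=D(t)\,\mathcal D_y(v-ct,\,w-t).$$
If $D(t_0)=0$, then $\mathcal D_y$ vanishes on the complex line $cv+c'^2w=t_0$. This is impossible, because distinct exponentials are linearly independent over the polynomials. So $D$ has no zeros, and $D=e^{\alpha t}$ for some $\alpha$.

As in Proposition 1, the absence of focal points gives $-(cB\oplus0)\le S\le cB\oplus0$ on each parallel hypersurface. Hence $\nabla^2f$ annihilates $\mathbb R^l$.

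Thus $f=cf_1+f_2$, where $f_2$ is affine on $\mathbb R^l$, and $f_1$ is a function on $X$ with $|\nabla f_1|=1$ and constant Laplacian. By Proposition 1, $f_1$ or $-f_1$ is a Busemann function. ∎
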